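\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks[2]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\noi}{\noindent}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\al}{\alpha}
\newcommand{\dl}{\delta}
\newcommand{\g}{\gamma}
\newcommand{\G}{\Gamma}
\newcommand{\s}{\sigma}
\newcommand{\Ld}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\wt}{\widetilde}
\newcommand{\dd}{\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}

\begin{document}

\title[Polynomial growth of Sobolev norms on the circle]
{Polynomial Growth of Higher Sobolev Norms\\ for periodic NLS with a decaying potential:\\ Optimality of the Exponent $\frac12$}
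\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct turbulent solutions to the defocusing nonlinear Schr\"odinger equation (NLS) on the circle, with a quintic or higher power and a small smooth potential which tends to zero as $t\to\infty$. For each $\al<\frac12$ close to $\frac12$, we find such a potential and a solution, bounded in $H^1$, with
\[\|u(t)\|_{H^s}\sim(1+t)^{\al(s-1)}\]
for all $t\ge0$ and all $s>1$ close to $1$. The upper bound with $\al=\frac12$ holds in this class of equations, so that the exponent $\frac12$ given by normal forms and modified energies is optimal there. We also obtain polynomial growth for every large $s$. In contrast, the linear equation with the same potentials has only subpolynomial growth. The proof combines a normal form reduction near a plane wave with a chirped excitation of seven families of four-wave resonances.
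\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Our subject is the defocusing nonlinear Schr\"odinger equation (NLS) on $\T=\R/2\pi\Z$:
\begin{equation}\label{NLS}
iu_t-u_{xx}+|u|^{2p}u+V(t,x)u=0,\qquad (x,t)\in\T\times\R_+.
\end{equation}
Here $p\ge2$ is an integer, and $V$ is real, smooth, and bounded together with all its derivatives. We have $u_t=i\,\dd H/\dd\bar u$ for\footnote{Integrals over $\T$ are taken with respect to $dx/2\pi$. The notation $A\lesssim B$ stands for $A\le CB$, and $A\sim B$ for $A\lesssim B\lesssim A$.}
\[H(t,u)=\int_\T|u_x|^2+\frac1{p+1}|u|^{2p+2}+V|u|^2 .\]
The mass $M=\int_\T|u|^2$ is conserved and $|\frac{d}{dt}H|\le M\|V_t\|_{L^\infty}$. Thus solutions with data in $H^s$, $s\ge1$, are global. The question is how fast the $H^s$-norm, $s>1$, can grow while the $H^1$-norm stays bounded.

When $V=0$, polynomial upper bounds go back to Bourgain \cite{B96} and Staffilani \cite{St}; see also Sohinger \cite{So}. The later results take the form
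\begin{equation}\label{bound}
\|u(t)\|_{H^s}\lesssim(1+t)^{\al(s-1)+}.
\end{equation}
Bourgain \cite{B04} obtained $\al=\frac12$ for $p=2$ by normal forms. Colliander, Kwon, and Oh \cite{CKO} added the upside-down $I$-method and reached $\al=1$ for $p\ge3$. Berti, Planchon, Tzvetkov, and Visciglia \cite{BPTV} then obtained $\al=\frac12$ for all powers and integer $s$ by modified energies. To our knowledge, the value $\frac12$ has not been lowered for any $p\ge2$.

These bounds have not been expected to be sharp. Bourgain \cite{B00} conjectured that the growth for defocusing NLS on tori is $O(t^\varepsilon)$ for every $\varepsilon>0$. A principal piece of evidence is his theorem \cite{B99} that this is true for the \emph{linear} equation $iu_t-u_{xx}+Vu=0$ with any $V$ as above.

The arguments behind \eqref{bound} are insensitive to a smooth potential. In Appendix, we check that they give the following statement.

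\begin{theorem}\label{thm1}
Let $1<s\le2$, and let $u$ be a solution to \eqref{NLS} with $u(0)\in H^s$ and $\sup_t\|u(t)\|_{H^1}<\infty$. Then $\|u(t)\|_{H^s}\lesssim(1+t)^{\frac12(s-1)}$.
\end{theorem}

Our main result shows that polynomial growth does occur, and that the exponent $\frac12$ cannot be lowered.

\begin{theorem}\label{thm2}
Let $p\ge2$ and $\frac25\le\al<\frac12$. There is $\g=\g(\al)>0$ with the following property. Let $R=1$ or $R\ge1/\g$. Then there exist a real potential $V$, which is a trigonometric polynomial of fixed degree in $x$ and satisfies
\begin{equation}\label{decay}
|\dd_t^j\dd_x^lV(t,x)|\le C_{j,l}(1+t)^{-\g},\qquad j,l\ge0,
\end{equation}
and a solution $u\in C(\R_+;H^{(1+\g)R})$ to \eqref{NLS} such that
\begin{equation}\label{growth}
\|u(t)\|_{H^s}\sim(1+t)^{\al(\frac sR-1)}\qquad\text{for all }t\ge0,\quad R\le s\le(1+\g)R.
\end{equation}
Moreover, $u(t)-\int_\T u(t)\to0$ uniformly as $t\to\infty$. Both $\sup_t\|u(t)\|_{H^1}$ and any given $C^K$-norm of $V$ can be taken arbitrarily small.
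\end{theorem}

We spell out the two cases.
\begin{itemize}
\item[(a)] With $R=1$, the estimate \eqref{bound} fails for every $\al<\frac12$, even for small solutions and small decaying potentials. The solution approaches the circle of constants uniformly, while its kinetic energy stays away from zero. Thus all of the kinetic energy escapes to infinite frequency.
\item[(b)] With $R$ large, the subpolynomial bound fails in $H^s$ for every sufficiently large $s$. Hence the theorem of \cite{B99} has no analogue for \eqref{NLS} even at high regularity.
\end{itemize}

\begin{remark}\rm
The potential is constructed together with the solution, and we do not settle the case $V=0$. For that case, Theorem \ref{thm2} says that an improvement of $\al=\frac12$ in \eqref{bound} for all $s>1$ would need an argument which breaks down under perturbations of the form \eqref{decay}. Note also that $\g\to0$ as $\al\to\frac12$. It is therefore the coefficient $\al$ which is shown to be optimal, and not the power of $t$ at a fixed $s$. We do not obtain $C^\infty$ data.
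\end{remark}

Let us compare with other lower bounds. On $\T^2$, arbitrarily large finite growth is due to Colliander, Keel, Staffilani, Takaoka, and Tao \cite{CKSTT}; see also \cite{GK}. Unbounded orbits of the autonomous cubic equation were found on $\R\times\T^2$ in \cite{HPTV}, and recently on $\T^2$ by Chen \cite{Chen}, with subpolynomial rates. These constructions use rectangles of frequencies, which do not exist on the circle. There, Gr\'ebert and Thomann \cite{GT} found a periodic exchange among four modes of the quintic equation. The closest results in form are those with a smooth potential decaying to zero. They are due to Faou and Rapha\"el \cite{FR} and Chabert \cite{Ch1,Ch2}, who treat linear equations and the cubic harmonic oscillator in two dimensions. In these works the growth is logarithmic.

\medskip

We now describe the proof. A smooth potential cannot supply the energy needed to move a high frequency. We use it only to trigger interactions of the nonlinearity. Near a plane wave, three waves can merge into one if
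\begin{equation}\label{res}
n_1+n_2+n_3=n_4,\qquad n_1^2+n_2^2+n_3^2=n_4^2 .
\end{equation}
The simplest example, $(2,2,-1;3)$, is the resonance of \cite{GT} with two frequencies at zero. Waves of frequency $N$ and unit energy interact in this way in time $N^2$, which corresponds to $\al=\frac12$. There are three difficulties.

First, the plane wave detunes \eqref{res}, and the self-interaction of each mode detunes it further as soon as some energy has moved. We restore the resonance by a weak potential $\varrho(t)\cos x$, whose frequency follows the changing amplitudes. This is the autoresonance principle of the physics literature; see \cite{FF}.

Second, the same potential acts on infinitely many other solutions of \eqref{res}. Those inside our frequency set are kept apart by the $O(n^{-2})$ term of the dispersion relation. (The corresponding shift on $\T^2$ is matched by a separate harmonic for each interaction in \cite{Chen}.) All the others are swept through resonance too quickly to have an effect.

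Third, we need a sparse frequency set on which \eqref{res} can carry \emph{all} the energy upwards. We use seven geometric progressions, for which this property reduces to a $7\times7$ determinant.

As in \cite{Me,FR}, the solution is built backwards from $t=\infty$.

\medskip

The plan of the paper is the following. Section \ref{SEC:2} contains the normal form reduction, and Section \ref{SEC:3} the arithmetic of the frequency set. In Section \ref{SEC:4}, we drive one resonance at a time. These steps are put together in Section \ref{SEC:5}, where Theorem \ref{thm2} is proved. Theorem \ref{thm1} is treated in Appendix.

\section{Normal Form Reduction}\label{SEC:2}

\subsection{Coordinates near a plane wave}\label{SUBSEC:2.1}

After dividing $u$ by $\sqrt M$, we may assume that the mass is $1$ and that the nonlinearity is $\mu|u|^{2p}u$, where $\mu=M^p$ is small. Put $a=p\mu$. All functions are even in $x$. Following \cite{FGL}, we write
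\[u=e^{i\varphi}\big(\sqrt{1-m}+v\big),\qquad v=\sum_{n\ge1}v_n\sqrt2\cos nx,\qquad m=\sum_{n\ge1}|v_n|^2 .\]
By gauge invariance, $\dot v_n=i\,\dd H/\dd\bar v_n$ with
\begin{equation}\label{Hred}
H=\sum_n n^2|v_n|^2+\frac{\mu}{p+1}\int_\T\big|\sqrt{1-m}+v\big|^{2p+2}+\int_\T V\big|\sqrt{1-m}+v\big|^2 .
\end{equation}
For $V=0$, the quadratic part of $H$ is $\sum_n n^2|v_n|^2+2a(\Re v_n)^2$. The symplectic map $v=\B w$ given by
\[v_n=\lambda_n\Re w_n+i\lambda_n^{-1}\Im w_n,\qquad\lambda_n=(1+2a/n^2)^{-1/4},\]
turns it into $\sum_n\om_n|w_n|^2$, where
\begin{equation}\label{omega}
\om_n=n^2\sqrt{1+2a/n^2}=n^2+a-\frac{a^2}{2n^2}\big(1+O(\mu)\big).
\end{equation}
We write $I_n=|w_n|^2$. Given $s_0>1$ and $N\ge1$, we use the norm
\[\|w\|_N=\sum_{n\ge1}(1+n/N)^{s_0}|w_n| .\]
It has the algebra property, uniformly in $N$.

Implicit constants may depend on $p$, $s_0$, $\mu$, and the integer $L$ below, except that those in $O(\mu)$ and $O(\mu^2)$ do not depend on $\mu$. They never depend on $N$, on frequency indices, or on the parameters of the potential.

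\subsection{Normal form in the presence of a pulse}

Fix a smooth function $\chi_0$ which vanishes on $(-\infty,\frac14]$ and equals $1$ on $[\frac34,\infty)$. A \emph{pulse} is a potential of the form
\begin{equation}\label{pulse}
V=2r\chi(rt)\cos\vartheta\,\cos x,\qquad\vartheta=\nu t+\phi,\qquad-r^{-1}\le t\le\tau+r^{-1},
\end{equation}
up to a translation in time. Here $\chi(y)=\chi_0(y+1)\chi_0(r\tau+1-y)$, $r>0$ is small, and $|\nu-a|\le a^2$. We call $[0,\tau]$, where $\chi(rt)=1$, the \emph{plateau}.

Let $e_n$ be the unit sequences. Denote by $\K$ the set of all $k=e_{n_1}+e_{n_2}+e_{n_3}-e_{n_4}$ such that
\[n_1^2+n_2^2+n_3^2=n_4^2,\qquad|n_1\pm n_2\pm n_3\pm n_4|\le2\ \text{ for some signs}.\]
For such $k$, put $w^k=w_{n_1}w_{n_2}w_{n_3}\bar w_{n_4}$.

\begin{proposition}\label{PROP:NF}
Fix $L\ge8$ and let $\mu$ be small. For small $r$, there is a change of variables $v=\G(t,w)$ on a fixed small ball with the following properties.

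\noi\textup{(a)} We have $\|\G(t,0)\|_1\lesssim r$ and
\[\|\G(t,w)-\G(t,0)-\B w\|_N\lesssim(r+\|w\|_N)\|w\|_N .\]
Near the ends of the pulse, $\G(t,\cdot)$ is a map $\G_0$ which does not depend on the pulse, and $\G_0(0)=0$.

\noi\textup{(b)} The equation becomes
\[\dot w_n=i\om_n(t)w_n+i\frac{\dd Z}{\dd\bar w_n}(t,w)+\mathcal R_n,\qquad\|\mathcal R\|_N\lesssim\|w\|_N^4+r^{L/2}.\]
Here $\om_n(t)$ is real and independent of $\phi$, and $Z$ is real and quartic, with $\|\dd Z/\dd\bar w\|_N\lesssim\|w\|_N^3$. For $V=0$ and $v=\G_0(w)$, this holds with $r=0$ and $Z=\sum c_{nn'}I_nI_{n'}$, where $(c_{nn'})$ is real, symmetric, and has bounded entries.

\noi\textup{(c)} On the plateau, $\om_n(t)=\wt\om_n(r,\nu)$ is constant, and
\begin{equation}\label{Z}
Z=\sum_{n,n'}c_{nn'}I_nI_{n'}+r^2Y+2r^2\Re\Big(e^{-2i\vartheta}\sum_{k\in\K}b_kw^k\Big)+r^4Z' .
\end{equation}
The $b_k$ are bounded and $\|\dd Z'/\dd\bar w\|_N\lesssim\|w\|_N^3$. The real polynomial $Y$ has bounded coefficients and consists of monomials $w_{n_1}w_{n_2}\bar w_{n_3}\bar w_{n_4}$ with
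\begin{equation}\label{static}
n_1^2+n_2^2=n_3^2+n_4^2,\qquad|n_1\pm n_2\pm n_3\pm n_4|\le2\ \text{ for some signs}.
\end{equation}
\end{proposition}

\begin{proof}
Write $w^+=w$ and $w^-=\bar w$. We consider terms
\[r^j\,\pi\,e^{i\ell\vartheta}\sum_{\bar n}c(\bar n)\,w^{\epsilon_1}_{n_1}\cdots w^{\epsilon_d}_{n_d},\qquad|\ell|\le j .\]
Here $\pi$ is a product of $\chi$ and its derivatives at $rt$, which is empty only if $j=0$. The coefficients $c(\bar n)$ are bounded, and they vanish unless
\begin{equation}\label{mom}
|n_1\pm\cdots\pm n_d|\le j\ \text{ for some signs},\qquad n_1+\dots+n_d\equiv\ell\pmod 2 .
\end{equation}
We call $2j+d$ the \emph{weight} of the term, and we discard terms with $d=0$. The Taylor series of $H\circ\B$ consists of $\sum\om_nI_n$ and of such terms of weight at least $3$.

By \eqref{mom}, each index is determined by the others up to boundedly many choices. Therefore
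\begin{equation}\label{multi}
\Big\|\Big(\sum_{\bar n:\,\eqref{mom},\ n_d=n}\ \prod_{i<d}|f_i(n_i)|\Big)_n\Big\|_N\lesssim\prod_{i<d}\|f_i\|_N .
\end{equation}
For the same reason, the Poisson bracket of two terms of weights $W$ and $W'$ is a sum of terms of weight $W+W'-2$.

For a monomial, put $D=\sum\epsilon_in_i^2$ and $\Delta=\sum\epsilon_i$. Along the linear flow, it oscillates with frequency
\begin{equation}\label{div}
\sum\epsilon_i\om_{n_i}+\ell\nu=D+a(\Delta+\ell)+O(\mu^2),
\end{equation}
provided that its weight is at most $L$. The modulus of \eqref{div} is at least $\frac12$ if $D\ne0$, and at least $\frac a2$ if $D=0\ne\Delta+\ell$.

We remove such monomials by Lie transforms, weight by weight up to $L$. The generator is the monomial divided by $\pm i$ times \eqref{div}. Its time derivative contributes one further term, in which $\pi$ is differentiated. That term has an extra factor $r$, and hence a higher weight. We make two passes.
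\begin{itemize}
\item The first pass removes all monomials with $D\ne0$.
\item The second pass removes those with $D=0\ne\Delta+\ell$. It creates no monomial of weight at most $L$ with $D\ne0$.
\end{itemize}
By \eqref{multi}, the time-one flows of the generators are analytic in $(r,w,\bar w)$ on a fixed ball, uniformly in $N$, when $\vartheta$ and the derivatives of $\chi$ are regarded as parameters.\footnote{The chain rule is applied to smooth solutions, and the resulting integral identity extends by density.} This gives (a). The vector field of the remainder of weight greater than $L$ is $O((\sqrt r+\|w\|_N)^L)$. We put it in $\mathcal R$, together with the terms with $d\ge5$.

The remaining monomials satisfy $D=0$ and $\Delta=-\ell$. By \eqref{mom}, $\ell$ is even, and hence so is $d$. If $d=2$, the monomial is $I_n$ and $\ell=0$. If $d=4$, then $\Delta\in\{0,\pm2\}$. If moreover $j=0$, then $\Delta=0$, and the monomial is $I_nI_{n'}$, because a pair of integers is determined by its sum and its sum of squares. This proves (b).

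On the plateau, only the terms with $\pi=\chi^j$ survive, and for them $j\equiv\ell\pmod 2$. Hence $j$ is even, and (c) follows.
\end{proof}

\subsection{The coefficients}

\begin{lemma}\label{LEM:coef}
Let $\mu$ be small.

\noi\textup{(a)} We have $\dd_\nu\wt\om_n=O(r^2)$ and $\wt\om_n=\om_n+\om_\infty+O(r^2n^{-2})$, where $\om_\infty=O(r^2)$ does not depend on $n$.

\noi\textup{(b)} We have $c_{nn'}=\mu(\beta_0-\beta\,\mathbf 1_{n=n'})+O(\mu^2)$, where $\beta=p^2(p+1)/8$ and $\beta_0$ depends only on $p$.

\noi\textup{(c)} Suppose that all the indices of $k\in\K$ are at least $3$, and that $n_1\pm n_2\pm n_3\pm n_4=0$ for some signs. Then $|b_k|\gtrsim1$.
\end{lemma}

\begin{proof}
(a) The second pass has no linear generators, and its quadratic generators are diagonal. Thus $\wt\om_n$ is already determined by the first pass. It equals $\om_n$ plus a polynomial in $r^2$ without constant term. The bound on $\dd_\nu\wt\om_n$ follows by differentiating the divisors.

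Let $f(n)$ be the coefficient of $r^j$ in this polynomial. We claim that, for large $n$, $f$ is an even analytic function of $1/n$, bounded on a fixed disc uniformly in $\nu$. This gives $f(n)=f(\infty)+O(n^{-2})$, as required.

Expand the iterated brackets. Then $f(n)$ is a finite sum over trees, whose vertices are monomials of $H\circ\B$, whose edges carry the contracted indices, and whose two free legs carry $n$. Each summand is a constant times the coefficients of the vertices, divided by the divisors \eqref{div} of certain subtrees. Cut an edge and apply \eqref{mom} to one side. We see that the edges on the path between the two legs have indices $n+i$, $|i|\le j$, and that all other indices are at most $j$.

Hence each vertex and each subtree has either no large index or two of them, $n+i$ and $n+i'$. For large $n$, the integrals of products of cosines in \eqref{Hred} depend on these only through $|i-i'|$. Whether a subtree has $D=0$ also depends on them only through $|i-i'|$. So $n$ enters only through $\lambda_{n+i}^{\pm1}$ and through divisors $\pm\om_{n+i}\pm\om_{n+i'}+\text{const}$. Such a divisor is either independent of $n$, or of size $\gtrsim|n|$ for large complex $n$. This proves analyticity. Finally, $\lambda_n$ and $\om_n$ are even in $n$. Replacing $n$ by $-n$ therefore amounts to replacing each $i$ by $-i$, which permutes the summands.

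\smallskip

(b) For $V=0$, the quartic part of \eqref{Hred} is $\mu$ times
\begin{equation}\label{quartic}
\frac{p^2(p+1)}4\int_\T|v|^4+2\binom{p+1}3\Re\int_\T v^3\bar v,
\end{equation}
plus multiples of $\mu\Re\int v^4$, $\mu m\Re\int v^2$, and $\mu m^2$. The map $\B$ and the removal of the cubic terms change its coefficients by $O(\mu^2)$. The part of $\int|v|^4$ with $D=0$ is $2m^2-\frac12\sum|v_n|^4$. This proves (b).

\smallskip

(c) We work on the plateau. After the first pass, let $g_k$, $g_k'$, and $\varsigma_n$ be the coefficients of $w^k$, $r^2e^{-2i\vartheta}w^k$, and $r^2e^{-2i\vartheta}I_n$, respectively. At this point there is no term with $j=1$, and no cubic term with $j=0$.

Hence, in the second pass, the coefficient of $r^2e^{-2i\vartheta}w^k$ changes only once. This happens through the bracket of $r^2e^{-2i\vartheta}\sum\varsigma_nI_n$ with the generator which removes $g_kw^k$. Thus
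\begin{equation}\label{bk}
b_k=g_k'-g_k\,\frac{k\cdot\varsigma}{k\cdot\om}.
\end{equation}
We have $k\cdot\om=2p\mu+O(\mu^2)$. Since $p\ge2$, \eqref{quartic} gives $g_k\ge c\mu-O(\mu^2)$ with an absolute constant $c>0$.

The divisors of the first pass stay away from zero as $\mu,\nu\to0$. So $g'_k$ and $\varsigma_n$ are within $O(\mu)$ of their values at $\mu=\nu=0$. At that point, with $\varrho=2r\cos\vartheta$, we have $H=\sum n^2I_n+\varrho H_1$, where
\[H_1=\sqrt{2(1-m)}\,\Re w_1+\sum_{n\ge1}\Re(w_n\bar w_{n+1}).\]
The terms of order $\varrho^2$ left by the first pass form the part with $D=0$ of $\frac12\varrho^2\{H_1,F_1\}$, where $\{\sum n^2I_n,F_1\}=-H_1$. Since $m$ commutes with the last sum in $H_1$, the restriction of this part to $w_1=w_2=0$ is
\[-\frac{\varrho^2}2(1-m)+\frac{\varrho^2}4\sum_{n\ge3}\Big(\frac1{2n-1}-\frac1{2n+1}\Big)I_n .\]
It follows that $g_k'=O(\mu)$ and $\varsigma_n=\frac12+\frac1{2(4n^2-1)}+O(\mu)$ for $n\ge3$. Therefore $|k\cdot\varsigma|\ge1-O(\mu)$, and \eqref{bk} gives (c).
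\end{proof}

\section{The Frequency Set}\label{SEC:3}

\subsection{Resonances}

Let $q=419$. This is a prime congruent to $3$ modulo $4$. Define
\[\cS=\big\{q\,c\,2^j:\ c\in\{1,3,5,7,15,21,49\},\ j\ge0\big\}.\]
We call $j$ the \emph{level} of $qc2^j$. Let $\K_0$ be the set of $k\in\K$ with all indices in $\cS$, and put $\Psi(k)=\sum_nk_nn^{-2}$.

Finitely supported real sequences on $\cS$ are identified with elements of $\R[X]^7$, by writing $X^j[c]$ for $e_{qc2^j}$. Consider the following seven elements of $\K_0$.
\[
\begin{array}{l|l|l}
 & (n_1,n_2,n_3;n_4)/q & q^2\Psi\\ \hline
k^1=(1+2X)[1]-[3] & (1,2,2;3) & 25/18\\
k^2=(1+2X)[5]-[15] & (5,10,10;15) & 1/18\\
k^3=(1+2X)[7]-[21] & (7,14,14;21) & 25/882\\
k^4=X[1]+(1+X)[3]-[7] & (2,3,6;7) & 325/882\\
k^5=X[7]+(1+X)[21]-[49] & (14,21,42;49) & 325/43218\\
k^6=X^2[1]+(1+X^2)[5]-[21] & (4,5,20;21) & 9061/88200\\
k^7=[15]+X^3[3]+X^3[5]-[49] & (15,24,40;49) & 110449/17287200
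\end{array}
\]
In each row, $n_4=n_2+n_3-n_1$.

\begin{lemma}\label{LEM:arith}
\textup{(a)} $\K_0=\{X^jk^i:\ j\ge0,\ 1\le i\le7\}$.

\noi\textup{(b)} There is an absolute constant $c>0$ such that $|\Psi(k)-\Psi(k')|\ge c(\Psi(k)+\Psi(k'))$ for distinct $k,k'\in\K_0$.

\noi\textup{(c)} If $k\in\K_0$ and $k'\in\K\setminus\K_0$, then $(k'-k)\cdot k\le-1$.

\noi\textup{(d)} If \eqref{static} holds and $\{n_1,n_2\}\ne\{n_3,n_4\}$, then at most one of the four indices, counted with multiplicity, lies in $\cS$.
\end{lemma}

\begin{proof}
(a) The indices are multiples of $q$, so \eqref{res} holds exactly after inserting signs. Then $n_1n_2+n_2n_3+n_3n_1=0$. Consequently, up to order, the indices divided by $q$ are
\[d\,\big(yz,\ y(y+z),\ z(y+z);\ y^2+yz+z^2\big)\]
with positive integers $d$ and coprime $y\le z$. The odd number $y^2+yz+z^2$ must divide $15$, $21$, or $49$. This leaves $(y,z)=(1,1),(1,2),(1,4),(3,5)$. The possible odd parts of $d$ give the seven rows and the quadruple $(6,9,18;21)$, which is excluded by the entry $9$.

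(b) We have $\Psi(X^jk^i)=4^{-j}\Psi(k^i)$. No ratio of two different entries in the last column is a power of $4$.

(c) We have $k'\cdot k=k_{n_1'}+k_{n_2'}+k_{n_3'}-k_{n_4'}$, and at least one of these four terms vanishes. If the indices of $k$ are distinct, then $k'\cdot k\le3$ and $k\cdot k=4$. Otherwise, $k\cdot k=6$, and $k'\cdot k\ge6$ would force $n_1'=n_2'=n_3'$. This is impossible, since $3$ is not a square.

(d) Insert signs so that $n_1+n_2-n_3-n_4=e$ with $|e|\le2$. By parity $e$ is even, and $e\ne0$ because the two pairs differ. If $q$ divides $n_1$ and $n_2$, then it divides $n_3^2+n_4^2$, and hence $n_3$, $n_4$, and $e$. This is impossible.

By symmetry, it remains to exclude $n_1,n_3\in\pm\cS$. Put $P=n_1-n_3$ and $Q=n_1+n_3$. Both are nonzero multiples of $q$. Consecutive elements of $\cS$ have ratio at least $\frac{49}{48}$, so $|Q|\le97|P|$. From $PQ=(P-e)(n_2+n_4)$, we see that the integer $l=n_2+n_4-Q$ satisfies $l(P-e)=eQ$. Thus $l$ is a nonzero multiple of $q$. On the other hand, $|l|\le4|Q|/|P|\le388<q$.
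\end{proof}

\subsection{Redistribution of the actions}

Every $k\in\K$ is annihilated by the kinetic energy $\E(d)=\sum n^2d_n$. The next lemma shows that, with the help of finitely many low modes, the resonances in $\K_0$ generate everything else.

\begin{lemma}\label{LEM:span}
Let $J\ge5$, and let $d$ be a real sequence supported on the levels $\le J+1$ of $\cS$. Then $d=\sum_ky_kk$, where each $k$ is either
\begin{equation}\label{allowed}
\text{an element of $\K_0$ with levels $\le J+10$,\quad or $e_n$ with $n\in\cS$ of level $\le5$,}
\end{equation}
and $|y_k|\lesssim J\|d\|_{\ell^\infty}+|\E(d)|$.
\end{lemma}

\begin{proof}
Let $\mathsf M(X)$ be the $7\times7$ matrix with columns $k^1,\dots,k^7$. We use $k^1,\dots,k^5$ to eliminate $[3],[15],[21],[7],[49]$. Then $k^6$ and $k^7$ become
\begin{gather*}
(1+X^2)[5]-(1+6X+9X^2+4X^3)[1],\\
(1+2X+X^3)[5]-(1+8X+20X^2+15X^3+2X^4)[1].
\end{gather*}
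This gives
\begin{equation}\label{det}
\det\mathsf M=\pm2X^4(X+1)(X-4).
\end{equation}
Note that $\E(d)=q^2\sum_cc^2d_c(4)$ for $d=\sum_cd_c(X)[c]$. Since $4$ is a simple root of \eqref{det}, the range of $\mathsf M(4)$ is exactly the kernel of the linear form $(c^2)_c$.

By Euclidean division, $d=X^4(X+1)d'+d''$, where $\deg d''\le4$ and the coefficients of $d'$ and $d''$ are $O(J\|d\|_{\ell^\infty})$. It follows that $|\E(d')|\lesssim J\|d\|_{\ell^\infty}+|\E(d)|$. Subtract $q^{-2}\E(d')[1]$ from $d'$, and change $d''$ accordingly. Now $\E(d')=0$ and $\deg d''\le5$, and all coefficients obey the asserted bound.

Since $d'(4)$ lies in the range of $\mathsf M(4)$, the vector $(\operatorname{adj}\mathsf M)d'$ vanishes at $X=4$. Write it as $(X-4)y$. Expanding $(X-4)^{-1}$ in powers of $X$, we see that $\|y\|_{\ell^\infty}\lesssim\|d'\|_{\ell^\infty}$. By \eqref{det}, $d=\pm\frac12\mathsf My+d''$. Finally, $\deg\operatorname{adj}\mathsf M\le10$, so $\deg y\le J+5$.
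\end{proof}

\section{Driving a Single Resonance}\label{SEC:4}

\subsection{Parameters}

Let $\al$ and $R$ be as in Theorem \ref{thm2}. Define $\dl\in(0,\frac18]$ by $\al^{-1}=2+4\dl$, and set
\[\g=\dl/400,\qquad s_0=(1+\g)R,\qquad L=\lceil6/\dl\rceil .\]
We then fix a small $\mu$. To an integer $J$, we associate
\begin{gather*}
N=2^J,\qquad\rho=N^{-R},\qquad\s=\rho^\dl,\qquad\Ld=\s^{-1/100}=\rho^{-4\g},\\
r=\s^{3/2},\qquad\tau=\s^{-1}\rho^{-2},\qquad h=\Ld^{-3}\rho^2 .
\end{gather*}
Throughout, $J$ is large, $o(1)$ refers to $J\to\infty$, and $\|\cdot\|=\|\cdot\|_N$. We write $w^\perp$ for the restriction of $w$ to the complement of $\cS$. Note that $r^2\tau=\s^2\rho^{-2}$, $r^{L/2}\le\rho^4$, and $\rho\le\s^8$.

Let $k\in\K_0$ have levels $\le J+10$. By Lemma \ref{LEM:coef} (a) and the intermediate value theorem, there is $\nu_k$ with $|\nu_k-a|\le a^2/2$ and $2\nu_k=k\cdot\wt\om(r,\nu_k)$. Define the nonlinear frequencies
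\[\Omega_n(w)=\wt\om_n(r,\nu_k)+2\sum_{n'}c_{nn'}|w_{n'}|^2 .\]
For $k'\in\K_0$, \eqref{omega} and Lemma \ref{LEM:coef} (a) give
\[k'\cdot\wt\om(r,\nu_k)=2a+2\om_\infty-\tfrac12a^2\big(1+O(\mu)+o(1)\big)\Psi(k').\]
Also, $\Psi(k)\gtrsim N^{-2}\ge\rho^2$. By Lemma \ref{LEM:arith} (b), there is therefore $c_0\in(0,1)$, independent of $J$, such that
\begin{equation}\label{sep}
|(k'-k)\cdot\Omega(w)|\gtrsim\rho^2\qquad\text{for }k'\in\K_0\setminus\{k\},\quad\|w\|\le2c_0\rho .
\end{equation}

\subsection{One pulse}

For $k'\in\K$, let $|w|^{k';n}$ denote the product $|w^{k'}|$ with one factor $|w_n|$ omitted. We set it to zero if $k_n'=0$.

\begin{lemma}\label{LEM:pulse}
Let $k$ be as above and $|\xi|\le\s^2\Ld^{-5}\rho^2$. Suppose that
\[\|w\|\le2c_0\rho,\qquad\|w^\perp\|\le2\s^{\frac13}\rho,\qquad|w_n|^2\ge\tfrac12\Ld^{-\frac94}\rho^2\ \text{ when }k_n\ne0 .\]
Then there is a pulse which takes $w$ to a state $w'$ with $|w_n'|=|z_n+\eta_n|$, where
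\begin{gather}
|z_n|^2=|w_n|^2+\xi k_n+O(\s^4\rho^2|k_n|),\label{P1}\\
|\eta_n|\lesssim\eta_n'+\frac{\s^2}{\rho^2}\sum_{k'\in\K\setminus\K_0}\min\Big(1,\frac1{\tau|(k'-k)\cdot\Omega(w)|}\Big)|w|^{k';n},\qquad\|\eta'\|\lesssim\s^{\frac83}\rho.\label{P2}
\end{gather}
During the pulse, $\||w(t)|-|w|\|\lesssim\s^2\rho$.
\end{lemma}

\begin{proof}
Choose $2\nu=k\cdot\Omega(w)$, so that $|\nu-\nu_k|\lesssim\rho^2$. The phase $\phi$ is chosen at the end.

Before and after the plateau, each $w_n$ is rotated by an angle which does not depend on $\phi$, up to an error of norm $O(\rho^3/r)\le\s^3\rho$. Let $w^*$ be the rotated state at the start of the plateau, without this error.

On the plateau, we absorb into the linear part all monomials of the first two terms of \eqref{Z} which have the form $I_nI_{n'}$. This produces real frequencies $\Omega_n(t)$. Put $\zeta_n=w_n\exp(-i\int_0^t\Omega_n)$. As long as $\|w(t)\|\lesssim\rho$, we have $\|\dot\zeta\|\lesssim r^2\rho^3$. By continuity, $\|\zeta(t)-w^*\|\lesssim\s^2\rho$ on $[0,\tau]$. With Lemma \ref{LEM:coef} (a), this yields
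\[\tau\,|\Omega_n(t)-\Omega_n(w)|\lesssim\tau\s^2\rho^2=\s .\]

In the integral equation for $\zeta(\tau)$, we may therefore replace $\zeta(t)$ by $w^*$, and $\int_0^t\Omega_n$ by $t\Omega_n(w)$. The error has norm $O(\s^3\rho)$. The terms $r^4Z'$ and $\mathcal R$ also contribute $O(\s^3\rho)$. Three contributions remain.

\medskip
\noi$\bullet$ {\bf The rest of $Y$:} By Lemma \ref{LEM:arith} (d), each term of its vector field has at least two factors from $w^\perp$. By \eqref{multi}, it contributes $O(\s^{8/3}\rho)$.

\medskip
\noi$\bullet$ {\bf The monomials $w^{k'}$, $k'\ne k$:} The contribution of $k'$ to the $n$-th component is at most a constant times
\[r^2|w|^{k';n}\,\Big|\int_0^\tau e^{it(k'-k)\cdot\Omega(w)}dt\Big| .\]
By \eqref{sep} and \eqref{multi}, the sum over $k'\in\K_0$ has norm $O(\s^3\rho)$. The other $k'$ give the sum in \eqref{P2}.

\medskip
\noi$\bullet$ {\bf The monomial $w^k$:} Its phase is constant. Let $z$ be $w^*$ plus its contribution. Then
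\[|z_n|^2=|w_n|^2+2\s^2\rho^{-2}k_n\Im\big(e^{-2i\phi}b_k(w^*)^k\big)+O(\s^4\rho^2|k_n|).\]
By Lemma \ref{LEM:coef} (c), $|b_k(w^*)^k|\gtrsim\Ld^{-9/2}\rho^4$. Hence $\phi$ can be chosen so that \eqref{P1} holds.
\end{proof}

\subsection{A train of pulses}

For a single pulse, the sum in \eqref{P2} may be as large as the intended effect. We now show that it is small on average.

\begin{lemma}\label{LEM:move}
Let $k$ be as in \eqref{allowed}, and choose a sign $\pm$. Suppose that
\begin{equation}\label{M0}
\|w\|\le c_0\rho,\qquad\|w^\perp\|\le\s^{\frac13}\rho,\qquad|w_n|^2\ge\Ld^{-\frac94}\rho^2\ \text{ when }k_n\ne0 .
\end{equation}
Then there is a potential on a time interval of length $O(\Ld^2\s^{-3}\rho^{-2})$ which takes $w$ to a state $w'$ with
\begin{equation}\label{M1}
\sum_n\big||w_n'|^2-|w_n|^2\mp hk_n\big|\le\s^{\frac12}\rho^2,\qquad\big\|(|w'|-|w|)\mathbf 1_{k_n=0}\big\|\le\s^{\frac25}\rho .
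\end{equation}
The potential vanishes near the ends of the interval, has degree at most $49\cdot32q$ in $x$, and satisfies $|\dd_t^j\dd_x^lV|\le C_{j,l}\,r$. On the whole interval, $\||w(t)|-|w|\|=o(\rho)$.
\end{lemma}

\begin{proof}
\noi$\circ$ Case (a): $k=e_n$. Take $V=f(t)\sqrt2\cos nx$, where $f\in C_c^\infty(0,1)$ is real and of size $O(\rho)$, and use the coordinates $\G_0$. Up to an error of norm $O(\rho^2)$, the solution on $[0,1]$ is that of the linear system
\[\dot w_{n'}=i\om_{n'}w_{n'}+i\lambda_nf(t)\mathbf 1_{n'=n}.\]
The map $f\mapsto\int e^{-i\om_nt}f\,dt$ sends a fixed two-dimensional space of real test functions onto $\mathbb C$. So we can prescribe $w_n(1)$, and the claim follows.

\medskip
\noi$\circ$ Case (b): $k\in\K_0$. Put $B=\lceil\Ld^2\s^{-2}\rceil$ and $\xi=\pm h/B$. We apply Lemma \ref{LEM:pulse} $B$ times in a row. Denote the states by $w^{(b)}$, with $w^{(0)}=w$, and the errors by $\eta^{(b)}$. We show by induction on $b\le B$ that
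\begin{equation}\label{M2}
\sum_n\big||w_n^{(b)}|^2-|w_n|^2-b\xi k_n\big|\le\s^{\frac12}\rho^2,\qquad\sum_{i<b}\|\eta^{(i)}\|\le\s^{\frac25}\rho .
\end{equation}
This implies the lemma.

Assume \eqref{M2} up to some $b<B$, and put $W_n=\max_{i\le b}|w_n^{(i)}|$. If $k_n=0$, then $W_n\le|w_n|+\sum_{i<b}|\eta_n^{(i)}|$. If $k_n\ne0$, the action has changed by $O(h)$. Hence $\|W\|\le2c_0\rho$ and $\|W^\perp\|\le2\s^{1/3}\rho$, and Lemma \ref{LEM:pulse} applies to $w^{(b)}$.

Let $k'\in\K\setminus\K_0$. The entries of $k'-k$ add up to zero, so $\beta_0$ drops out of
\[\varkappa:=2\sum_{n,n'}(k'-k)_nc_{nn'}k_{n'}=-2\mu\beta\,(k'-k)\cdot k+O(\mu^2).\]
By Lemma \ref{LEM:arith} (c), $\varkappa\ge\mu\beta$. By \eqref{M2}, we have
\[(k'-k)\cdot\Omega(w^{(i)})=(k'-k)\cdot\Omega(w)+i\xi\varkappa+O(\s^{\frac12}\rho^2),\qquad i=0,1,\dots,b .\]
Thus the detuning of $k'$ moves at a steady rate. Its modulus is below $\s^{1/2}\rho^2$ for at most $O(B\Ld^3\s^{1/2})$ values of $i$. For all other $i$, the minimum in \eqref{P2} is at most $\s^{1/2}$. So the sum of these minima over $i\le b$ is $O(B\Ld^3\s^{1/2})$, uniformly in $k'$.

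We now bound $|w^{(i)}|$ by $W$ in \eqref{P2}, sum over $i$, and use \eqref{multi}. This gives
\[\sum_{i\le b}\|\eta^{(i)}\|\lesssim\big(\Ld^2\s^{\frac23}+\Ld^5\s^{\frac12}\big)\rho=o(\s^{\frac25}\rho).\]
If $n\in\cS$, then $W^{k';n}$ contains a factor from $W^\perp$. Hence
\[\sum_{i\le b}\|\eta^{(i)}\mathbf 1_\cS\|\lesssim\big(\Ld^2\s^{\frac23}+\Ld^5\s^{\frac56}\big)\rho .\]
Finally, $|z_n|\lesssim\rho$ on $\cS$, and $|z_n|\lesssim\s^{1/3}\rho$ off $\cS$. By \eqref{P1}, the first sum in \eqref{M2} for $b+1$ is at most a constant times
\[\big(B\s^4+\Ld^2\s^{\frac23}+\Ld^5\s^{\frac56}+\Ld^{10}\s\big)\rho^2=o(\s^{\frac12}\rho^2).\]
This closes the induction.
\end{proof}

\section{The Cascade: Theorem \ref{thm2}}\label{SEC:5}

The equation is invariant under $(u,V)(t)\mapsto(\bar u,V)(-t)$. We may therefore construct a solution on $(-\infty,0]$ whose energy comes down from infinite frequency. We write $\rho_J$ and $\Ld_J$ when the dependence on $J$ matters.

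\subsection{Descending by one level}

Fix a small $A>0$. For $n\in\cS$ of level $j$, define the target actions
\[I_n^J=\begin{cases}A_J\,\rho_J^2\,(\Ld_j/\Ld_J)^2,&j\le J,\\ \rho_j^2\,\Ld_j^{-2},&j>J.\end{cases}\]
If $R\ge1/\g$, we take $A_J=A$. If $R=1$, then $\E(I^J)=A_J(S+o(1))+o(1)$ with a constant $S>0$. In this case we choose $A_J$ so that $\E(I^J)=AS$, and then $A_J\to A$.

We say that $w$ is \emph{at stage $J$} if
\begin{align}
&\big||w_n|^2-I_n^J\big|\le\Ld^{-\frac52}\rho^2\quad\text{for $n\in\cS$ of level $\le J+10$},\label{S1}\\
&\|w\,\mathbf 1_{\{n\in\cS\text{ of level}>J+10\}}\|\le\Ld^{-\frac12}\rho,\label{S2}\\
&\|w^\perp\|\le\s^{\frac13}\rho.\label{S3}
\end{align}

\begin{proposition}\label{PROP:stage}
Let $A$ be small and $J$ large. Suppose that $w$ is at stage $J+1$. Then there is a potential on a time interval of length $T_J=\rho_J^{-1/\al}$ which takes $w$ to stage $J$. It vanishes near the ends and has the degree and the bounds in Lemma \ref{LEM:move}. On the whole interval,
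\begin{equation}\label{S4}
\|w(t)\|\le\rho,\qquad|w_{qN}(t)|\gtrsim\sqrt A\,\rho .
\end{equation}
\end{proposition}

\begin{proof}
All parameters refer to $J$. First, we claim that $w$ satisfies \eqref{S2} and \eqref{S3} with right-hand sides reduced by a fixed factor less than $1$. Indeed, $\|\cdot\|_N\le2^{(1+\g)R}\|\cdot\|_{2N}$, whereas passing from $J$ to $J+1$ divides these right-hand sides by at least $2^{(1+2\g)R}$. The level $J+11$ adds only $O(\Ld^{-1}\rho)$ to \eqref{S2}. Similarly, \eqref{S1} holds with $I^{J+1}$ in place of $I^J$, and with a factor $\frac14$.

Apply Lemma \ref{LEM:span} to $d=I^J-I^{J+1}$. We have $\|d\|_{\ell^\infty}\lesssim\rho^2$. If $R=1$, then $\E(d)=0$. If $R\ge1/\g$, then $|\E(d)|\lesssim N^2\rho^2\le\Ld^{1/2}\rho^2$. In both cases, $d$ is a sum of $O(J)$ terms $y_kk$ with $|y_k|\lesssim\Ld^{1/2}\rho^2$.

Let a parameter $\theta$ increase from $0$ to $1$. Each time that $\theta|y_k|/h$ reaches a positive integer, we apply Lemma \ref{LEM:move} to $k$, with the sign of $y_k$. Ties are broken arbitrarily. There are at most $\Ld^4$ applications.

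Each $n$ occurs in boundedly many $k$. Hence, as long as the lemma has been applicable, \eqref{M1} gives
\begin{equation}\label{S5}
\big||w_n|^2-(I_n^{J+1}+\theta d_n)\big|\le\tfrac14\Ld^{-\frac52}\rho^2+O(h)+\Ld^4\s^{\frac12}\rho^2\le\tfrac12\Ld^{-\frac52}\rho^2
\end{equation}
on the levels $\le J+10$. The left-hand sides of \eqref{S2} and \eqref{S3} have increased by at most $\Ld^4\s^{2/5}\rho=o(\s^{1/3}\rho)$. So both still hold with room to spare.

On the levels $\le J+10$, both $I^J$ and $I^{J+1}$ are $\gtrsim A\Ld^{-2}\rho^2$. Moreover, \eqref{S5} implies $\|w\|\lesssim(\sqrt A+o(1))\rho$. Thus \eqref{M0} holds if $A$ is small and $J$ is large, and the next application is justified. We also obtain \eqref{S4}.

The total time used is $O(\Ld^6\s^{-3}\rho^{-2})$, which is less than $T_J=\s^{-4}\rho^{-2}$. For the remaining time, we set $V=0$. By Proposition \ref{PROP:NF} (b), this changes $|w|$ by $O(\rho^4T_J)=O(\s^4\rho)$ in norm. In view of \eqref{S5} with $\theta=1$, the final state is at stage $J$.
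\end{proof}

\subsection{Proof of Theorem \ref{thm2}}

Fix a large $J_0$, and put $t_J=-\sum_{J_0\le j<J}T_j$ for $J\ge J_0$. Given $J_*>J_0$, we start at time $t_{J_*}$ from $w_n=(I_n^{J_*})^{1/2}$ on the levels $\le J_*+10$ of $\cS$, and $w_n=0$ elsewhere. This state is at stage $J_*$. Applying Proposition \ref{PROP:stage} for $J=J_*-1,\dots,J_0$, we obtain a smooth potential and a solution $u$ on $[t_{J_*},0]$.

Let $t\in[t_{J+1},t_J]$. For $0\le s\le s_0$, we have $\|v\|_{H^s}\lesssim N^s\|v\|_N$. Also, the coefficient of $\G(t,0)$ at $qN$ is $O(rN^{-s_0})=o(\rho)$. Hence \eqref{S4} and Proposition \ref{PROP:NF} (a) give
\begin{equation}\label{final}
\begin{gathered}
\|u(t)\|_{H^s}\lesssim1+N^{s-R},\qquad|\widehat u(t,qN)|\gtrsim\sqrt A\,N^{-R},\\
\Big\|u(t)-\int_\T u(t)\Big\|_{L^\infty}\lesssim r,\qquad|\dd_t^j\dd_x^lV|\le C_{j,l}\,r .
\end{gathered}
\end{equation}
The constants do not depend on $J$ or $J_*$.

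Now let $J_*\to\infty$. We use the Arzel\`a--Ascoli theorem, with the equation providing the bound on $u_t$. Along a subsequence, the potentials converge in $C^\infty_{\rm loc}$, and the solutions converge in $C_{\rm loc}H^s$ for every $s<s_0$. The limit solves the equation on $(-\infty,0]$ and satisfies \eqref{final} for all $J\ge J_0$. It is continuous in $H^{s_0}$ by persistence of regularity.

On $[t_{J+1},t_J]$, we have $1+|t|\sim N^{R/\al}$, with constants depending on $J_0$. In particular, $r\sim(1+|t|)^{-3\al\dl/2}$, and $3\al\dl/2>\g$. We reverse time and multiply $u$ by $\sqrt M$. Then \eqref{final} gives \eqref{decay}, \eqref{growth}, and the uniform convergence.

Lastly, Proposition \ref{PROP:NF} (a) and \eqref{S4} show that $\|u(t)\|_{H^1}\le C\sqrt M$ with an absolute constant $C$, once $J_0$ is large. This is small if $\mu$ is small. For fixed $\mu$, any given $C^K$-norm of $V$ tends to zero as $J_0\to\infty$. Theorem \ref{thm2} is proved.

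\appendix

\section{On Theorem \ref{thm1}}

The argument combines the ideas of \cite{B04,CKO,BPTV}. We include it only to confirm that the potential does no harm. Here $u_n=\widehat u(t,n)$, $n\in\Z$, and constants may depend on $V$ and $\sup_t\|u(t)\|_{H^1}$.

For $N,K\ge1$, put $\psi(y)=\min\{(y^s-N^{2s})_+,K\}$ and $E(t)=\sum\psi(n^2)|u_n|^2$. Up to constant factors, $E'$ is the sum of
\begin{equation}\label{A1}
\sum_{n_1-n_2+\dots-n_{2p+2}=0}D_\psi\,u_{n_1}\bar u_{n_2}\cdots\bar u_{n_{2p+2}}
\end{equation}
and
\begin{equation}\label{A2}
\sum_{n_1,n_2}\big(\psi(n_1^2)-\psi(n_2^2)\big)\widehat V(t,n_2-n_1)\,u_{n_1}\bar u_{n_2},
\end{equation}
where $D_\psi=\sum(-1)^j\psi(n_j^2)$. Put $D=\sum(-1)^jn_j^2$, and let $n_1^*\ge n_2^*\ge\cdots$ be the moduli of the frequencies. Then $n_2^*\sim n_1^*$, and $D_\psi=0$ unless $n_1^*>N$.

By the mean value theorem, $|D_\psi|\lesssim(n_1^*)^{2s-2}(|D|+(n_3^*)^2)$. If $n_4^*\ll n_3^*$, then $|D|\gtrsim(n_3^*)^2$. This is clear if the two largest frequencies enter $D$ with the same sign. Otherwise, their difference has modulus close to $n_3^*$, and their sum has modulus at least $2n_3^*$. Since $s\le2$, we conclude that
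\[|D_\psi|\lesssim N^{2s-4}\,n_1^*n_2^*\,\big(|D|+n_3^*n_4^*\big).\]

In \eqref{A2}, and in the part of \eqref{A1} with $|D|>n_3^*n_4^*$, we integrate by parts in time against the linear phase. This divides the multipliers by $n_1^2-n_2^2$ and by $D$, respectively. Each resulting term is a multilinear form in $u$, $|u|^{2p}u+Vu$, $V$, and $V_t$, all of which are bounded in $H^1$. Its multiplier is $O(N^{2s-4})$ times the product of the two largest frequencies. Placing these two factors in $\ell^2$ and the others in $\ell^1$, we bound the term by $CN^{2s-4}$.

In the rest of \eqref{A1}, the multiplier is $O(N^{2s-4}n_1^*n_2^*n_3^*n_4^*)$. On each unit time interval, $u$ is bounded in the Bourgain space $X^{1,1}$, since $|u|^{2p}u+Vu$ is bounded in $H^1$. Sharp time cutoffs are bounded on $X^{1,3/8}$. We take absolute values of the space-time Fourier transforms. For the four largest frequencies, we use the embedding $X^{0,3/8}\subset L^4_{t,x}$ of \cite{B93}, and for the others $X^{1,1}\subset L^\infty_{t,x}$. The integral over the interval is then $O(N^{2s-4})$.

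Thus $E(t)\le E(0)+C(1+t)N^{2s-4}$, uniformly in $K$. Letting $K\to\infty$, we obtain
\[\|u(t)\|_{H^s}^2\lesssim\|u(0)\|_{H^s}^2+N^{2s-2}+(1+t)N^{2s-4}.\]
The choice $N=(1+t)^{1/2}$ proves Theorem \ref{thm1}.

\end{document}
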